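\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{enumerate}
\usepackage[a4paper]{geometry}

\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}

\newenvironment{demo}{\medbreak\noindent{\sc Proof :}}{\hfill$\square$\medbreak}
\newenvironment{demof}[1]{\medbreak\noindent{\sc Proof of {#1} :}}{\hfill$\square$\medbreak}

\newcommand\R{{\mathbb R}}
\newcommand\K{{\mathbb K}}
\newcommand\PP{{\mathbb P}}
\newcommand\Pb{{\mathbf P}}
\newcommand\CC{{\mathcal C}}
\newcommand\diam{\operatorname{diam}}
\newcommand\Leb{\operatorname{Leb}}

\begin{document}

\title{\textbf{$\CC^\infty$ cocycles over expanding maps have continuous Lyapunov exponents}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract :} We prove that the Lyapunov exponents of $\CC^\infty$ cocycles of $2\times2$ matrices over an expanding map depend continuously on the cocycle, without any fiber bunching assumption. This fails in the $\CC^r$ topology for every finite $r$. The reference measure is the absolutely continuous invariant measure or, on the circle, any H\"older equilibrium state. Following an idea of D.Burguet \cite{Bur}, we compare the oscillation of a product of matrices with its size by means of Yomdin's theory. The resulting estimate takes the place of the missing unstable holonomy.

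\section{Introduction}

Let $T$ be a continuous map of a compact space $M$, let $\mu$ be an ergodic measure, and let $A:M\to GL_2(\K)$ be continuous, with $\K=\R$ or $\mathbb C$. The products $A^n(x)=A(T^{n-1}x)\cdots A(x)$ have two Lyapunov exponents $\lambda^+(A)\geq\lambda^-(A)$. The first is upper semicontinuous in $A$ and their sum is continuous. Whether each of them is continuous is one of the basic questions of the theory \cite{Via}.

Over invertible aperiodic maps the answer is negative in the $\CC^0$ topology, by the theorem of R.Ma\~n\'e and J.Bochi \cite{Boc}. Smoothness alone does not help: Y.Wang and J.You found discontinuities in the $\CC^\infty$ topology over irrational rotations \cite{WY}. Positive results come from the randomness of the base. For independent matrices, H.Furstenberg and Y.Kifer proved continuity under an irreducibility assumption \cite{FK}. This assumption was removed by C.Bocker-Neto and M.Viana in dimension two \cite{BV}, and by A.Avila, A.Eskin and M.Viana in any dimension \cite{AEV}. Over a hyperbolic base, L.Backes, A.Brown and C.Butler proved continuity for $2\times2$ cocycles with uniform stable and unstable holonomies \cite{BBB}. Such holonomies exist when the cocycle is fiber bunched, that is when $\|A\|\|A^{-1}\|$ is small compared with the hyperbolicity of the base. Without bunching there are discontinuities in H\"older topologies \cite{BV}, \cite{But}.

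Over an expanding map the stable holonomy is trivial, but in general there is no unstable one. Whether one holonomy is enough for continuity is a question of M.Viana, discussed in \cite{FM}. There C.Freijo and K.Marin prove continuity under a nonuniform bunching condition, which requires the exponents to be close to each other. M.Viana and J.Yang showed that over expanding maps certain cocycles without invariant sections are continuity points even for the $\CC^0$ topology \cite{VY}. To our knowledge the question has remained open for general smooth cocycles, already at diagonal cocycles over the doubling map. The two theorems below show that the answer is positive in class $\CC^\infty$ and negative in every finite class.

\begin{theo}\label{intro}
Let $T$ be a $\CC^\infty$ expanding map of a compact connected manifold $M$. Let $\mu$ be its absolutely continuous invariant probability measure or, when $M$ is the circle, the equilibrium state of any H\"older potential. Then $\lambda^+$ and $\lambda^-$ are continuous on $\CC^\infty(M,GL_2(\K))$.
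\end{theo}

\begin{theo}\label{sharp}
Let $T$ be the doubling map of $\R/\mathbb Z$ and let $\mu$ be the Lebesgue measure. For every integer $r\geq1$ there is a diagonal cocycle $A\in\CC^\infty(\R/\mathbb Z,SL_2(\R))$ at which $\lambda^+$ is discontinuous for the $\CC^r$ topology.
\end{theo}

The method comes from the construction of symbolic extensions by D.Burguet \cite{Bur}. He cuts Bowen balls into pieces on which the oscillation of $DT^n$ is small compared with its norm, and the number of pieces is governed by the defect of multiplicativity of the norm. He also indicates that, as in Yomdin's theory \cite{Yom}, using more derivatives should lower this cost. We apply the same principle to the maps $y\mapsto A^n(y)v$. In our setting the inverse branches of $T$ do the cutting, and the count of pieces becomes a bound for the probability of a bad branch. Reparametrizations have already been used to prove the entropic continuity of the exponents of the derivative of a diffeomorphism, by J.Buzzi, S.Crovisier and O.Sarig on surfaces \cite{BCS} and by D.Burguet, G.Liao and Y.Tong in higher dimension \cite{BLT}. There a drop of the exponents forces a drop of the entropy. That mechanism is not available here, because the fiber has no influence on the base.

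Section 2 fixes the notation. In Section 3 we state the Main Theorem, in which the map and the measure also vary, and we deduce it from two propositions. One is a criterion for continuity, proved in Section 4. The other is the oscillation estimate, proved in Section 5. Theorem \ref{sharp} is proved in Section 6, and the last section lists the cases we do not cover.

\section{Preliminaries}

From now on $M$ is a compact connected Riemannian manifold of dimension $d$. We fix $0<\delta\leq1/4$ such that the balls of radius at most $4\delta$ are convex and lie in exponential charts.

\subsection{Expanding maps and weights}

Let $T:M\to M$ be a $\CC^r$ map with $|D_xTv|\geq\sigma|v|$ for some $\sigma>1$. Every expanding map satisfies this for a suitable metric. A \emph{weight} is a H\"older function $g:M\to(0,1)$ with $\sum_{Ty=x}g(y)=1$ for all $x$. We put
$$Qf(x)=\sum_{Ty=x}g(y)f(y).$$
We use the following form of Ruelle's theorem \cite{Rue}. There is a unique probability measure $\mu$ with $\int Qf\,d\mu=\int f\,d\mu$ for all $f$. It is $T$-invariant and ergodic, it has full support, and $Q^nf\to\int f\,d\mu$ uniformly for every continuous $f$. The equilibrium state of any H\"older potential is obtained in this way. In particular the iterated preimages of any point are dense, and bounded $Q$-invariant functions are constant almost everywhere.

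A \emph{past} of $x$ is a sequence $(x_i)_{i\geq0}$ with $x_0=x$ and $Tx_{i+1}=x_i$. Let $\Pb_x$ be the law of the random past in which $x_{i+1}=y$ is chosen with probability $g(y)$, and let $\Pb=\int\Pb_x\,d\mu(x)$. Under $\Pb$ the shifted sequence $(x_{n+i})_{i\geq 0}$ again has law $\Pb$.

A past of $x$ determines inverse branches $\psi_n$ of $T^n$ on $B(x,4\delta)$ with $\psi_n(x)=x_n$. They contract distances by $\sigma^{-n}$, and their covariant derivatives satisfy
\begin{equation}\label{branch}
\|\nabla^j\psi_n\|\leq C\sigma^{-n},\qquad 1\leq j\leq r.
\end{equation}
Indeed, by the chain rule and induction on $j$, we have $\|\nabla^j\psi_{n+1}\|\leq\sigma^{-1}\|\nabla^j\psi_n\|+C\sigma^{-2n}$. The branches identify the pasts of $x$ with those of any $y\in B(x,4\delta)$. If $\log g$ is $\alpha$-H\"older, then under this identification
\begin{equation}\label{dens}
\left|\log\frac{d\Pb_y}{d\Pb_x}\right|\leq C\,d(x,y)^\alpha .
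\end{equation}
Finally $T^nB(x,\delta)=M$ as soon as $\sigma^n\delta>\diam M$, and then $\mu(B(x,\delta))\geq(\min g)^n$.

\subsection{Lyapunov exponents}

A \emph{system} is a triple $(T,g,A)$ with $A:M\to GL_2(\K)$ continuous. Since $\lambda^++\lambda^-=\int\log|\det A|\,d\mu$, it is enough to study
\begin{equation}\label{inf}
\chi:=\lambda^+-\lambda^-=\inf_{n\geq1}\frac1n\int\log\frac{\|A^n\|^2}{|\det A^n|}\,d\mu\ \geq\ 0.
\end{equation}
We endow the projective line $\PP^1$ over $\K$ with the angle distance and we put
$$F(x,v)=(Tx,A(x)v),\qquad \Phi(x,v)=\log\frac{|A(x)v|^2}{|\det A(x)|\,|v|^2}.$$
The derivative of the projective map $A(x)$ at $v$ has norm $e^{-\Phi(x,v)}$. The $n$-th Birkhoff sum of $\Phi$ is the same expression with $A^n$ in place of $A$. Hence, for almost every $x$ and all $v$, the upper limit of the Birkhoff averages of $\Phi$ is at most $\chi$. When $\chi>0$, Oseledets' theorem gives a measurable line field $E$ with $A(x)E(x)=E(Tx)$ such that these averages tend to $-\chi$ for $v=E(x)$ and to $\chi$ for all other $v$.

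\subsection{Invariant families}

An \emph{invariant family} is a weakly continuous map $x\mapsto m_x$ from $M$ to the probability measures on $\PP^1$ such that, for every $x$,
\begin{equation}\label{family}
m_x=\sum_{Ty=x}g(y)\,A(y)_*m_y .
\end{equation}
The measure $m=\int m_x\,d\mu(x)$ on $M\times\PP^1$ is then $F$-invariant. We call the family \emph{maximal} if $\int\Phi\,dm=\chi$. In this case the Birkhoff averages of $\Phi$ tend to $\chi$ at $m$-almost every point. We measure the distance between two probability measures on $\PP^1$ by testing them against $1$-Lipschitz functions.

\section{Statements}

Fix an integer $r\geq2$ and real numbers $\sigma>1$, $a\geq1$, $0<\alpha\leq1$, $d-1<\theta\leq d$ and $K>0$.

\begin{defi}
We denote by $\mathcal S$ the set of systems $(T,g,A)$ such that :
\begin{enumerate}[(i)]
\item $|D_xTv|\geq\sigma|v|$ and $\|A(x)^{\pm1}\|\leq a$ for all $x$ and $v$ ;
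\item the $\CC^r$ norms of $T$ and $A$ and the $\alpha$-H\"older norm of $\log g$ are at most $K$ ;
\item $\mu(B(x,\rho))\leq K\rho^\theta$ for all $x\in M$ and $\rho>0$.
\end{enumerate}
\end{defi}

In this section and in Section 5 the letters $C$ and $c$ stand for positive constants depending only on $M$ and on these parameters. We put $\Lambda=2\log a+1$ and we assume
\begin{equation}\label{r}
r>\frac{4d\Lambda}{(\theta-d+1)\log\sigma}.
\end{equation}
The right-hand side does not involve $K$.

\begin{theo}[Main Theorem]\label{main}
Assume (\ref{r}). If $(T_k,g_k,A_k)\in\mathcal S$ converges uniformly to $(T,g,A)\in\mathcal S$, then the Lyapunov exponents converge.
\end{theo}

Condition (iii) holds with $\theta=d$ for the absolutely continuous measure. On the circle it holds for every weight, with some $\theta>0$ : an interval shorter than $\|T'\|_\infty^{-n}$ is mapped injectively by $T^n$, so its measure is at most $(\max g)^n$. A sequence of cocycles converging in $\CC^\infty$ satisfies (i) for some $a$, and is bounded in $\CC^r$ for an $r$ satisfying (\ref{r}). Thus Theorem \ref{intro} follows from the Main Theorem.

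\begin{coro}
For $T$ and $\mu$ as in Theorem \ref{intro}, the Lyapunov exponent of the Schr\"odinger equation $u_{n+1}+u_{n-1}+V(T^nx)u_n=zu_n$ is a continuous function of $(z,V)\in\mathbb C\times\CC^\infty(M,\R)$.
\end{coro}

\begin{coro}
Both Lyapunov exponents of the absolutely continuous invariant measure of an expanding map of the two-torus depend continuously on the map in the $\CC^\infty$ topology.
\end{coro}

For the second corollary take $A=DT$ and $g=h/(|\det DT|\,h\circ T)$, where $h$ is the invariant density. By the usual distortion estimate the Lipschitz norm of $\log h$ is locally bounded in $T$. So $h$ and $g$ vary continuously, by compactness and uniqueness.

\medbreak
The Main Theorem rests on two propositions. For a map $S:B\to\K^2\setminus\{0\}$ of class $\CC^r$ on a ball $B$, we compare its oscillation with its size through the ratio
$$\tau(S,B)=\frac{\max_{0\leq j\leq r}\sup_B\|\nabla^jS\|}{\inf_B|S|}.$$
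This ratio does not increase when $B$ is replaced by a smaller ball. A past of $x$, an integer $n\geq0$ and a unit vector $v$ define a map on $B(x,4\delta)$ :
$$S_n(y)=A^n(\psi_ny)\,v=A(\psi_1y)\cdots A(\psi_ny)\,v.$$

\begin{prop}\label{osc}
Assume (\ref{r}). For every system in $\mathcal S$, every $x\in M$, every $n\geq0$, every unit vector $v$ and every $t\geq0$,
$$\Pb_x\left(\tau(S_n,B(x,\delta))>e^t\right)\leq Ce^{-ct}.$$
\end{prop}

For a bunched cocycle the directions of the maps $S_n$ are equicontinuous along all pasts. Proposition \ref{osc} says that for a smooth cocycle this remains true along most pasts. The next statement shows that nothing more is needed.

\begin{prop}\label{crit}
Let $(T_k,g_k,A_k)$ and $(T,g,A)$ be systems such that $T_k\to T$ in $\CC^1$, and $g_k\to g$ and $A_k\to A$ uniformly. Assume that the $k$-th system has a maximal invariant family $(m^k_x)$, and that these families converge uniformly in $x$. Then $\chi_k\to\chi$.
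\end{prop}

Under these hypotheses $Q_kf\to Qf$ uniformly for every continuous $f$, so $\mu_k\to\mu$ by uniqueness.

\begin{demof}{the Main Theorem assuming Propositions \ref{osc} and \ref{crit}}
Consider a system in $\mathcal S$. Let $m^{(n)}_x$ be the law of the direction of $S_n(x)$, when the past has law $\Pb_x$ and $v$ is uniformly distributed on the unit sphere. The right-hand side of (\ref{family}) transforms $m^{(n)}$ into $m^{(n+1)}$.

Let $d(x,y)=\rho<\delta$. If $\tau(S_n,B(x,\delta))\leq\rho^{-1/2}$, the angle between $S_n(x)$ and $S_n(y)$ is at most $C\rho^{1/2}$. By Proposition \ref{osc} this condition fails with probability at most $C\rho^{c/2}$. Together with (\ref{dens}) this gives
\begin{equation}\label{equi}
\operatorname{dist}\big(m^{(n)}_x,m^{(n)}_y\big)\leq C\left(\rho^{1/2}+\rho^{c/2}+\rho^\alpha\right).
\end{equation}
By the Arzel\`a-Ascoli theorem, a subsequence of the averages $\frac1N\sum_{n<N}m^{(n)}_x$ converges uniformly to an invariant family, which also satisfies (\ref{equi}). This family is maximal, because
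$$\frac1N\sum_{n<N}\int\Phi\,dm^{(n)}=\frac1N\iint\log\frac{|A^N(z)v|^2}{|\det A^N(z)|}\,dv\,d\mu(z)\longrightarrow\chi .$$
Here we used that $\int\log|Bv|\,dv-\log\|B\|$ is bounded independently of the matrix $B\neq0$.

So every system in $\mathcal S$ has a maximal invariant family, with a common modulus of continuity. Consider now the sequence of the theorem. It is bounded in $\CC^2$, so $T_k\to T$ in $\CC^1$. Every subsequence has a further subsequence along which the families converge uniformly, and Proposition \ref{crit} gives $\chi_k\to\chi$. The sum of the exponents converges because $\mu_k\to\mu$.
\end{demof}

\section{Invariant families near a repelling line field}

This section uses no smoothness of the cocycle. The importance of continuous disintegrations, and the analysis of their heaviest atoms, go back to \cite{BV} and \cite{BBB}. We replace the energy estimates of these papers by a stopping argument for Furstenberg's martingale.

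\subsection{Atoms of invariant families}

\begin{lem}\label{atom}
Assume $\chi>0$ and let $(m_x)$ be an invariant family with $\int\Phi\,dm<\chi$. Then $E$ coincides almost everywhere with a continuous invariant line field, still denoted by $E$. Moreover there is $\kappa>0$ such that $m_x(\{E(x)\})=\kappa$ for every $x\in M$.
\end{lem}

\begin{demo}
We call \emph{moves} of $(x,v)$ the points $(y,A(y)^{-1}v)$ with $Ty=x$, and we put
$$\widehat Qf(x,v)=\sum_{Ty=x}g(y)f(y,A(y)^{-1}v).$$
The function $u(x,v)=m_x(\{v\})$ is upper semicontinuous, and $\widehat Qu=u$ by (\ref{family}). Hence $x\mapsto u(x,E(x))$ is $Q$-invariant, so it is almost everywhere equal to a constant $\kappa$. We have $\kappa>0$, for otherwise the ergodic theorem would give $\int\Phi\,dm=\chi$.

Let $\nu$ be the lift of $\mu$ to the graph of $E$, and let $\Gamma$ be its support. The measure $\nu$ is preserved by $\widehat Q$, so $\Gamma$ is stable under moves. By semicontinuity $u\geq\kappa$ on $\Gamma$. Let $b=\max_\Gamma u$ and $\Gamma'=\Gamma\cap\{u=b\}$. This set is compact, and it is stable under moves because $\widehat Qu=u$.

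The distance between a point of $\Gamma'$ and any other point of $\Gamma$ in the same fiber is bounded below. Otherwise, by continuity of the family, we would obtain in the limit a point of $\Gamma$ where $u\geq b+\kappa$. Therefore the number of points of $\Gamma'$ above $x$ is an upper semicontinuous function of $x$. It does not decrease when we pass to a preimage of $x$. The set where it is maximal is thus closed and stable under preimages, so it is all of $M$. It follows that $\Gamma'\to M$ is a covering, of some degree $q\geq1$, and that each $A(y)^{-1}$ is a bijection between the corresponding fibers of $\Gamma'$.

The same lower bound on distances now shows that $\Gamma'$ is open in $\Gamma$, so $\nu(\Gamma')>0$. The set of $x$ with $(x,E(x))\in\Gamma'$ is $T$-invariant, so it has full measure. Hence $\Gamma=\Gamma'$ and $b=\kappa$.

It remains to see that $q=1$. Let $\bar\nu$ be the lift of $\mu$ which gives equal mass to the $q$ points of each fiber of $\Gamma$. It has full support in $\Gamma$ and is preserved by $\widehat Q$. The indicator function $f$ of the graph of $E$ satisfies $\widehat Qf=f$ almost everywhere for $\bar\nu$. Let $f':\Gamma\to[0,1]$ be continuous, and let $p,p'$ lie on the same sheet above a small ball, with projections $x,x'$. A sequence of $n$ moves carries this sheet to a connected subset of $\Gamma$ whose projection has diameter $O(\sigma^{-n})$. The diameter of this subset therefore tends to zero uniformly. With (\ref{dens}) we get
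$$|\widehat Q^nf'(p)-\widehat Q^nf'(p')|\leq C\,d(x,x')^\alpha+o(1)\quad\text{as }n\to\infty,$$
where $C$ does not depend on $f'$. So a subsequence of $\widehat Q^nf'$ converges uniformly to a function $f''$ whose modulus of continuity does not depend on $f'$, and $\|f''-f\|_{L^1(\bar\nu)}\leq\|f'-f\|_{L^1(\bar\nu)}$. Letting $f'\to f$ in $L^1(\bar\nu)$, we find that $f$ agrees almost everywhere with a continuous function. This function equals $1$ at $\nu$-almost every point, hence on all of $\Gamma$. Thus $1=\int f\,d\bar\nu=1/q$.
\end{demo}

\subsection{Proof of Proposition \ref{crit}}

The limit $(m_x)$ of the families $(m^k_x)$ is an invariant family for $(T,g,A)$, and $\chi_k=\int\Phi_k\,dm^k$ tends to $\int\Phi\,dm$. By (\ref{inf}) this limit lies in $[0,\chi]$. Suppose that it is smaller than $\chi$. Then $\chi>0$ and Lemma \ref{atom} applies. The function $\varphi(x)=\Phi(x,E(x))$ is continuous and $\int\varphi\,d\mu=-\chi$. We write $B_x(\epsilon)$ for the open ball of radius $\epsilon$ around $E(x)$ in $\PP^1$.

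\medbreak\noindent\underline{\textbf{First step :} the sums of $\varphi$ along most pasts are bounded above.}\medbreak

Choose $N$ such that $\frac1N\sum_{i=1}^NQ^i\varphi\leq-3\chi/4$ on $M$, and put $h=\sum_{i=1}^{N}(1-\frac iN)Q^i\varphi$. Then
$$Q(\varphi+\chi/4+h)-h=\frac1N\sum_{i=1}^NQ^i\varphi+\chi/4\leq-\chi/2 .$$
Expanding the exponential, we find $\beta>0$ such that $Q(e^{\beta(\varphi+\chi/4+h)})<e^{\beta h}$ on $M$. The same inequality holds with $Q_k$ for large $k$. Let $\Pb^k_x$ be the law of the pasts for the $k$-th system, and put
$$\Sigma_n=\sum_{i=1}^n\left(\varphi(x_i)+\chi/4\right).$$
Then $e^{\beta(\Sigma_n+h(x_n))}$ is a positive supermartingale under $\Pb_x^k$. By the maximal inequality there is $R>0$ such that, for all $x$ and all large $k$,
\begin{equation}\label{drift}
\Pb^k_x\Big(\sup_n\Sigma_n>R\Big)\leq e^{\beta(2\|h\|_\infty-R)}\leq\kappa/10 .
\end{equation}

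\medbreak\noindent\underline{\textbf{Second step :} choice of three radii.}\medbreak

The functions $x\mapsto m_x(\overline{B_x(\epsilon)})$ are upper semicontinuous and decrease to the constant $\kappa$ as $\epsilon\to0$. By Dini's theorem the convergence is uniform. We may therefore choose $\epsilon_2>0$ so small that
$$\sup_x m_x\big(\overline{B_x(\epsilon_2)}\setminus\{E(x)\}\big)<\kappa/10$$
and that $\Phi(x,v)\leq\varphi(x)+\chi/8$ on $B_x(\epsilon_2)$. Next we choose $\epsilon_1<\epsilon_2/2$ such that $A(y)^{-1}B_{Ty}(3\epsilon_1)\subset B_y(\epsilon_2/2)$ for all $y$. Finally we put $\epsilon_0=\epsilon_1e^{-R}/2$. For large $k$, the following properties hold for all $x$ and $y$ :
\begin{enumerate}[(a)]
\item $\Phi_k(x,v)\leq\varphi(x)+\chi/4$ for $v\in B_x(\epsilon_2)$ ;
\item $A_k(y)^{-1}B_{T_ky}(2\epsilon_1)\subset B_y(\epsilon_2)$ ;
\item $m^k_x\big(\overline{B_x(\epsilon_2)}\setminus B_x(\epsilon_1)\big)<\kappa/10$ ;
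\item $m^k_x(B_x(\epsilon_0))\geq9\kappa/10$.
\end{enumerate}
Properties (c) and (d) are where we use that the families converge uniformly in $x$. We fix such a $k$, large enough for (\ref{drift}) to hold and for $\int\varphi\,d\mu_k+\chi/4$ to be negative.

\medbreak\noindent\underline{\textbf{Third step :} a small ball is trapped near $E$ with positive probability.}\medbreak

Along a past of $x$ we define
$$I_0=B_x(\epsilon_0),\qquad I_{n+1}=A_k(x_{n+1})^{-1}I_n,\qquad Z_n=m^k_{x_n}(I_n).$$
By (\ref{family}), $(Z_n)$ is a martingale under $\Pb^k_x$, with values in $[0,1]$. We stop it at the first time it is smaller than $\kappa/10$. By (d), the probability that this never happens is at least $8\kappa/10$. With (\ref{drift}) we conclude that the event
$$G=\{Z_n\geq\kappa/10\ \text{ and }\ \Sigma_n\leq R\ \text{ for all }n\}$$
satisfies $\Pb^k_x(G)\geq\kappa/2$.

We claim that on $G$ we have, for all $n$,
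$$I_n\subset B_{x_n}(2\epsilon_1)\qquad\text{and}\qquad\diam I_n\leq2\epsilon_0e^{\Sigma_n}.$$
This is clear for $n=0$. Assume it for $n$. By (b) we have $I_{n+1}\subset B_{x_{n+1}}(\epsilon_2)$. By (a) and (b), the derivative of $A_k(x_{n+1})^{-1}$ on the convex set $B_{x_n}(2\epsilon_1)$ has norm at most $e^{\varphi(x_{n+1})+\chi/4}$. Hence $\diam I_{n+1}\leq2\epsilon_0e^{\Sigma_{n+1}}\leq\epsilon_1$. Since $Z_{n+1}\geq\kappa/10$, property (c) forces $I_{n+1}$ to meet $B_{x_{n+1}}(\epsilon_1)$. So $I_{n+1}\subset B_{x_{n+1}}(2\epsilon_1)$, which proves the claim.

\medbreak\noindent\underline{\textbf{Fourth step :} conclusion.}\medbreak

Let $\mathcal N=\{(x,v):v\in B_x(2\epsilon_1)\}$. On $G$, if $v\in I_n$, the points $F_k^i(x_n,v)$ lie in $\mathcal N$ for $0\leq i\leq n$. When $x$ has law $\mu_k$, so does $x_n$. Therefore
$$m^k\Big(\bigcap_{i=0}^nF_k^{-i}\mathcal N\Big)\geq\iint\mathbf 1_G\,Z_n\,d\Pb^k_x\,d\mu_k(x)\geq\frac{\kappa^2}{20}.$$
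Letting $n\to\infty$, we find a set of positive $m^k$-measure whose orbits never leave $\mathcal N$. By (a), at almost every point of this set the limit of the Birkhoff averages of $\Phi_k$ is at most $\int\varphi\,d\mu_k+\chi/4<0$. But the family $(m^k_x)$ is maximal, so this limit equals $\chi_k\geq0$. This contradiction proves Proposition \ref{crit}. \hfill$\square$

\section{Oscillation of the cocycle along inverse branches}

We now prove Proposition \ref{osc}. Along any past, the ratio $\tau$ grows exponentially at a rate that does not depend on $r$. On the other hand, a map with $\tau\leq e^t$ is close to a polynomial on each of about $e^{dt/r}$ pieces. For large $r$ this number is so small that the map has bounded distortion around most points.

\subsection{Two facts on polynomials}

The first fact is a form of the classical device, used in \cite{Yom} and \cite{Gro}, of cutting along the zeros of all the derivatives.

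\begin{lem}\label{sign}
Let $p$ be a real polynomial of degree less than $r$ on $\R^d$. Assume that neither $p$ nor any of its partial derivatives, of any order, changes sign on the ball $B(y,\rho)$. Then $\rho^j\|D^jp\|\leq C|p(y)|$ on this ball for all $j\geq0$.
\end{lem}

\begin{demo}
We may take $y=0$ and $\rho=1$. The polynomials satisfying the assumption form a closed cone. By compactness it is enough to show that such a polynomial is zero if $p(0)=0$. In that case $0$ is an extremum of $p$, so the first derivatives of $p$ vanish at $0$. They satisfy the same assumption, and by induction all the derivatives of $p$ vanish at $0$.
\end{demo}

The second fact is a theorem of R.Wongkew \cite{Won}. If $p\neq0$ is a real polynomial of degree less than $r$ and $0<\rho\leq1$, the points of a unit ball within distance $\rho$ of $\{p=0\}$ form a set of volume at most $C(r,d)\rho$. This set is thus covered by $C\rho^{1-d}$ balls of radius $\rho$. In a chart of $M$, condition (iii) shows that its $\mu$-measure is at most $C\rho^{\theta-d+1}$.

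\subsection{Bounded distortion}

\begin{defi}
A map $S$ has \emph{bounded distortion at $y$ at scale $\rho$} if $\rho^j\|\nabla^jS\|\leq\frac12|S(y)|$ on $B(y,\rho)$ for $1\leq j\leq r$.
\end{defi}

In that case $\frac12|S(y)|\leq|S|\leq\frac32|S(y)|$ on $B(y,\rho)$. This is the analogue, with $r$ derivatives, of the assumption $(H_n)$ of \cite{Bur}. We put $\eta=\log\sigma/(4\Lambda)$, so that (\ref{r}) reads
\begin{equation}\label{eta}
\eta(\theta-d+1)>d/r .
\end{equation}
In particular $\eta>1/r$.

\begin{lem}\label{most}
There is a constant $t_0$ with the following property. If $t\geq t_0$ and $\tau(S,B(z,2\delta))\leq e^t$, then the points of $B(z,\delta)$ at which $S$ does not have bounded distortion at scale $e^{-\eta t}$ form a set of $\mu$-measure at most $Ce^{-ct}$.
\end{lem}

\begin{demo}
We normalize $S$ by $\inf|S|=1$ and we work in the exponential chart at $z$. Put $\rho=e^{-\eta t}$ and $\rho_0=e^{-t/r}$, so that $\rho/\rho_0\to0$ as $t\to\infty$. We cover $B(z,\delta)$ by $C\rho_0^{-d}$ cubes of side $\rho_0$. For large $t$ the concentric cubes of side $3\rho_0$ lie in $B(z,2\delta)$.

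Fix one of the cubes, and let $P$ be the Taylor polynomial of $S$ of degree $r-1$ at its center. On the tripled cube we have
$$\|D^j(S-P)\|\leq C\rho_0^{r-j}e^t=C\rho_0^{-j},\qquad0\leq j\leq r .$$
Since $|S|\geq1$, this gives $|P|\leq C|S|$ there.

Let $H$ be a large constant. Consider the real components of $P$ and their partial derivatives of all orders, and keep those which are not identically zero. We remove from the cube the points within distance $H\rho$ of a zero of one of these polynomials. If $y$ is a remaining point and $H\rho\leq\rho_0$, Lemma \ref{sign} gives, on the Euclidean ball of radius $H\rho$ around $y$,
$$\rho^j\|D^jS\|\leq C\left(H^{-1}+\rho/\rho_0\right)|S(y)|,\qquad1\leq j\leq r .$$
We choose $H$ and then $t_0$ large. As covariant derivatives are bounded combinations of partial derivatives, $S$ then has bounded distortion at $y$ at scale $\rho$.

In each cube we have removed a set of measure at most $C\rho^{\theta-d+1}$. The total measure removed is at most $C\rho_0^{-d}\rho^{\theta-d+1}$, which is at most $Ce^{-ct}$ by (\ref{eta}).
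\end{demo}

The next lemma describes what an inverse branch does to the ratio $\tau$.

\begin{lem}\label{trans}
Consider a past of $x$, an integer $m\geq0$ and a map $S$ defined on $B(x_m,4\delta)$. Let $S'(y)=A^m(\psi_my)S(\psi_my)$ on $B(x,4\delta)$. There is a constant $m_0$ such that, for every $m'\geq\max(m,m_0)$ :
\begin{enumerate}[(i)]
\item $\tau(S',B(x,4\delta))\leq e^{\Lambda m'}\,\tau(S,B(x_m,4\delta))$ ;
\item if $S$ has bounded distortion at $x_m$ at a scale $\rho\geq\sigma^{-m}$, then $\tau(S',B(x,4\delta))\leq e^{\Lambda m'}$.
\end{enumerate}
\end{lem}

\begin{demo}
Write $B=B(x,4\delta)$. Each factor $A\circ\psi_i$ of $A^m\circ\psi_m$ has norm at most $a$, and by (\ref{branch}) its derivatives of order at most $r$ are bounded by $C$. In a derivative of order at most $r$ of the product, at most $r$ factors are differentiated. Since also $|S'|\geq a^{-m}|S\circ\psi_m|$, the Leibniz rule gives
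$$\tau(S',B)\leq C(1+m)^ra^{2m}\,\tau(S\circ\psi_m,B).$$
By (\ref{branch}) we have $\tau(S\circ\psi_m,B)\leq C\tau(S,B(x_m,4\delta))$.

In case (ii) we have $\psi_m(B)\subset B(x_m,\rho)$. A derivative of $S\circ\psi_m$ of positive order is a sum of terms, each made of one factor $\nabla^iS$ and $i$ derivatives of $\psi_m$. Such a term is at most $C\rho^{-i}\sigma^{-mi}|S(x_m)|\leq C|S(x_m)|$. Hence $\tau(S\circ\psi_m,B)\leq C$.

Both statements follow, because $C(1+m')^ra^{2m'}\leq e^{\Lambda m'}$ for large $m'$.
\end{demo}

\subsection{Proof of Proposition \ref{osc}}

Fix $n$ and $v$. Given a past and $0\leq i\leq n$, let $S^{(i)}$ be the map $S_{n-i}$ associated with the past $(x_i,x_{i+1},\dots)$ of $x_i$. We write $\tau_i=\tau(S^{(i)},B(x_i,4\delta))$. Thus $S^{(n)}=v$ is constant, $S^{(0)}=S_n$, and $S^{(i)}$ is obtained from $S^{(i+m)}$ as in Lemma \ref{trans}. We put
$$t_j=\Lambda2^j,\qquad\rho_j=e^{-\eta t_j}=\sigma^{-2^j/4},$$
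and we fix an integer $l$ with $2^l\geq m_0$ and $t_l\geq t_0$.

\medbreak\noindent\underline{\textbf{First step :} the bad events at dyadic times.}\medbreak

For $j>l$ with $2^j\leq n$, let $\mathcal B_j$ be the event that $\tau_{2^j}\leq e^{t_j}$ but $S^{(2^j)}$ does not have bounded distortion at $x_{2^j}$ at scale $\rho_j$. We claim that
\begin{equation}\label{bad}
\Pb(\mathcal B_j)\leq Ce^{-c2^j}.
\end{equation}
Cover $M$ by finitely many balls $B(z,\delta)$. When $x_{2^j}\in B(z,\delta)$, we identify its past with a past of $z$. By (\ref{dens}), the joint law of $x_{2^j}$ and of this past is then at most $C\,\mu\otimes\Pb_z$. The restriction of $S^{(2^j)}$ to $B(z,2\delta)$ depends only on the past of $z$, and on $\mathcal B_j$ its ratio $\tau$ on that ball is at most $e^{t_j}$. We apply Lemma \ref{most} for each fixed past of $z$, and (\ref{bad}) follows.

\medbreak\noindent\underline{\textbf{Second step :} induction from the remote past to the present.}\medbreak

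Assume that none of the events $\mathcal B_j$ occurs. We show that $\tau_0\leq e^{2t_l}$. If $n<2^l$, this follows from Lemma \ref{trans} (i) applied to the constant map $v$. Otherwise let $J\geq l$ be the largest integer with $2^J\leq n$. Since $n-2^J<2^J$, the same lemma gives $\tau_{2^J}\leq e^{t_J}$.

Suppose that $\tau_{2^j}\leq e^{t_j}$ for some $j>l$. Since $\mathcal B_j$ does not occur, $S^{(2^j)}$ has bounded distortion at $x_{2^j}$ at scale $\rho_j$. With $m=2^{j-1}$ we have $\sigma^{-m}=\rho_j^2\leq\rho_j$, so Lemma \ref{trans} (ii) gives $\tau_{2^{j-1}}\leq e^{t_{j-1}}$. By descending induction $\tau_{2^l}\leq e^{t_l}$. One more application of Lemma \ref{trans} (i) gives $\tau_0\leq e^{2t_l}$. Summing (\ref{bad}) over $j>l$, we obtain
$$\Pb\left(\tau_0>e^{2t_l}\right)\leq Ce^{-c2^l}.$$
This holds for every large $l$. Changing the constants, we get $\Pb(\tau_0>e^t)\leq Ce^{-ct}$ for all $t\geq0$.

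\medbreak\noindent\underline{\textbf{Third step :} from almost every point to every point.}\medbreak

Fix $x\in M$. If a past of $x$ satisfies $\tau(S_n,B(x,\delta))>e^t$, then for every $y\in B(x,\delta)$ the corresponding past of $y$ satisfies $\tau_0>e^t$, because $B(x,\delta)\subset B(y,4\delta)$. By (\ref{dens}),
$$\mu(B(x,\delta))\;\Pb_x\left(\tau(S_n,B(x,\delta))>e^t\right)\leq C\,\Pb(\tau_0>e^t).$$
Since $\mu(B(x,\delta))\geq c$, Proposition \ref{osc} is proved. \hfill$\square$

\section{Discontinuity in finite smoothness}

We prove Theorem \ref{sharp}. As in \cite{Boc} and \cite{BV}, the perturbation sends the expanded direction onto the contracted one. Over a noninvertible map it cannot depend on the past of the orbit. We get around this by showing that the contracted direction of a triangular cocycle agrees with a $\CC^r$ line field on a large set.

Fix $b>r\log2$. Let $\xi$ be a $\CC^\infty$ function on $\R/\mathbb Z$ such that $\xi=-b$ on $[0,1/4]$ and $\chi:=\int\xi>r\log2+2$. Put $A=\operatorname{diag}(e^{\xi/2},e^{-\xi/2})$, so that $\lambda^+(A)-\lambda^-(A)=\chi$. We write $\xi_j=\sum_{i<j}\xi\circ T^i$.

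\subsection{The perturbation}

The series $W=\sum_{j\geq0}e^{-\xi_j}$ converges almost everywhere, and $W=1+e^{-\xi}\,W\circ T$. For $\epsilon>0$ we put
$$B=A\begin{pmatrix}1&\epsilon\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}-\epsilon W\\1\end{pmatrix},\qquad\text{so that}\qquad B\,w=e^{-\xi/2}\,w\circ T .$$

Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\chi-2]$ and to $1$ on $[\chi-1,+\infty)$. For $j_0\geq1$ we put
$$\widetilde W=\sum_{j<j_0}e^{-\xi_j}+\sum_{j\geq j_0}\vartheta(\xi_j/j)\,e^{-\xi_j}.$$
The $j$-th term of the second sum has $\CC^r$ norm $O(2^{rj}e^{-(\chi-2)j})$. So $\widetilde W$ is of class $\CC^r$, and $\widetilde W\geq1$. By the ergodic theorem we can choose $j_0$ such that $\widetilde W=W$ outside a set of measure $1/16$. Let $\zeta$ be a smooth function with values in $[0,1]$, supported in $(1/4,1/2)$, and equal to $1$ on a set of measure $3/16$.

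For $n\geq1$ let $J=2^{-n}[1/4,1/2]$. For $y\in J$ we have $W(y)=e^{bn}(c_n+W(2^ny))$, where the numbers $c_n=\sum_{i=1}^ne^{-bi}$ are bounded. We define
$$p(y)=\frac{\zeta(2^ny)}{\epsilon\,e^{bn}\big(c_n+\widetilde W(2^ny)\big)}\ \text{ on }J,\qquad p=0\ \text{ elsewhere},\qquad A'=B\begin{pmatrix}1&0\\-p&1\end{pmatrix}.$$
Then $\|p\|_{\CC^r}=O(\epsilon^{-1}2^{rn}e^{-bn})$. So $A'$ is arbitrarily $\CC^r$ close to $A$ if we choose first $\epsilon$ small and then $n$ large. There is a set $J'\subset J$ with $|J'|\geq|J|/2$ on which $p=1/(\epsilon W)$. For $y\in J'$ the last matrix above sends $e_1$ to $-p(y)w(y)$.

\subsection{The drop of the exponent}

Let $L=\lfloor1/(12|J|)\rfloor$ and $N=3L$. Let $\mathcal E$ be the set of $x$ such that $T^ix\in J'$ for some $i\in[L,2L)$, while $T^jx\notin J$ for all other $j\in[0,N)$. The interval $J$ corresponds to the binary word $0^{n+1}1$, whose occurrences cannot overlap. Hence $\Leb(J\cap T^{-j}J)\leq|J|^2$ for $j\geq1$, and for large $n$
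$$\Leb(\mathcal E)\geq L\left(|J|/2-3L|J|^2\right)\geq1/50 .$$

Let $\gamma>0$, and choose $m$ such that $\frac1m\int\log\|A^m\|^2\leq\chi+\gamma$. Put $f=\frac1m\log\|A^m\|^2+\gamma$. Every cocycle $D$ uniformly close to $A$ satisfies
$$\log\|D^t(x)\|^2\leq\sum_{j<t}f(T^jx)+C(m)\qquad\text{for all }t\text{ and }x,$$
as one sees by cutting the product into blocks of length $m$ in the $m$ possible ways. This applies to $B$ and $A'$ when $\epsilon$ is small and $n$ is large. By the ergodic theorem for $f$ and $\xi$, outside a set of $x$ whose measure tends to $0$ as $n\to\infty$, we have for all $0\leq i\leq i+t\leq N$ and $D\in\{B,A'\}$ :
$$\log\|D^t(T^ix)\|^2\leq\chi t+5\gamma N,\qquad|\xi_t(T^ix)-\chi t|\leq\gamma N,\qquad\log|w(T^Nx)|\leq\gamma N .$$

Let $x\in\mathcal E$ be such a point, and let $y=T^ix\in J'$. Then
$$A'^N(x)=B^{N-i}(y)\begin{pmatrix}1&0\\-p(y)&1\end{pmatrix}B^i(x),$$
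and the second row of $B^i(x)$ is $(0,e^{-\xi_i(x)/2})$. We treat the two rows separately and use $p\leq1$ :
$$\|A'^N(x)\|\leq e^{-\xi_{N-i}(y)/2}\,|w(T^Nx)|\,\|B^i(x)\|+2e^{-\xi_i(x)/2}\,\|B^{N-i}(y)\| .$$
Since $|N-2i|\leq N/3$, it follows that $\log\|A'^N(x)\|^2\leq\chi N/3+O(\gamma N)$. At the other nonexceptional points we have the bound $\chi N+5\gamma N$, and on the exceptional set the bound $O(N)$. By (\ref{inf}),
$$\lambda^+(A')-\lambda^-(A')\leq\frac1N\int\log\|A'^N\|^2\leq\chi-\frac{\chi}{75}+O(\gamma)+o(1)\leq\frac{99}{100}\chi$$
for $\gamma$ small and $n$ large. As $\det A'=\det A=1$, the exponent $\lambda^+$ is discontinuous at $A$. By upper semicontinuity, the perturbations can be replaced by $\CC^\infty$ ones. \hfill$\square$

\section{Beyond $2\times2$ cocycles over expanding maps}

\subsection{Invertible maps}
Section 4 uses that all the pasts of a point end in the same fiber, and that preimages are dense. Over an Anosov diffeomorphism a cocycle without bunching may have neither holonomy, and Lemma \ref{atom} has no obvious substitute. We do not know whether Theorem \ref{intro} holds in that setting.

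\subsection{Higher dimensions}
The proof of Proposition \ref{osc} works for matrices of any size. The trapping argument does not, since it needs a whole neighborhood of the repelling direction to contract in backward time. For larger matrices one would have to combine Proposition \ref{osc} with an analysis like that of \cite{AEV}. We have not done this.

\subsection{Other measures}
Condition (iii) is used only in Lemma \ref{most}, to bound the mass near algebraic hypersurfaces by a power of the distance which does not depend on the degree. In dimension $d\geq2$ our result leaves open the equilibrium states which do not satisfy this condition.

\begin{thebibliography}{99}

\bibitem{AEV} A.Avila, A.Eskin, M.Viana, \emph{Continuity of the Lyapunov exponents of random matrix products}, arXiv:2305.06009.

\bibitem{BBB} L.Backes, A.Brown, C.Butler, \emph{Continuity of Lyapunov exponents for cocycles with invariant holonomies}, J. Mod. Dyn. 12 (2018).

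\bibitem{Boc} J.Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem{BV} C.Bocker-Neto, M.Viana, \emph{Continuity of Lyapunov exponents for random two-dimensional matrices}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem{Bur} D.Burguet, \emph{$\CC^2$ surface diffeomorphisms have symbolic extensions}, arXiv:0912.2018; Invent. Math. 186 (2011).

\bibitem{BLT} D.Burguet, G.Liao, Y.Tong, \emph{Entropic continuity of Lyapunov exponents in arbitrary dimension}, arXiv:2611.34165.

\bibitem{But} C.Butler, \emph{Discontinuity of Lyapunov exponents near fiber bunched cocycles}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem{BCS} J.Buzzi, S.Crovisier, O.Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. 230 (2022).

\bibitem{FM} C.Freijo, K.Marin, \emph{Continuity of Lyapunov exponents for non-uniformly fiber-bunched cocycles}, Ergodic Theory Dynam. Systems 41 (2021).

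\bibitem{FK} H.Furstenberg, Y.Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983).

\bibitem{Gro} M.Gromov, \emph{Entropy, homology and semialgebraic geometry}, S\'eminaire Bourbaki, Ast\'erisque 145--146 (1987).

\bibitem{Rue} D.Ruelle, \emph{The thermodynamic formalism for expanding maps}, Comm. Math. Phys. 125 (1989).

\bibitem{Via} M.Viana, \emph{Lectures on Lyapunov exponents}, Cambridge University Press, 2014.

\bibitem{VY} M.Viana, J.Yang, \emph{Continuity of Lyapunov exponents in the $C^0$ topology}, Israel J. Math. 229 (2019).

\bibitem{WY} Y.Wang, J.You, \emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles}, Duke Math. J. 162 (2013).

\bibitem{Won} R.Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993).

\bibitem{Yom} Y.Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

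\end{thebibliography}

\end{document}
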